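\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The uniqueness threshold for differential equations\\ perturbed by fractional L\'evy noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how irregular a drift can be regularised by linear fractional stable motion. For every stability index $\alpha\in(0,2]$ and every Hurst index $H\in(0,1)$ we prove strong existence and path-by-path uniqueness for time-dependent drifts of H\"older--Besov regularity $\beta>1-\frac1{2H}$. The result extends to a large class of L\'evy-driven Volterra noises and requires no moment condition. In dimension $d\ge2$ we show that pathwise uniqueness can fail for every $\beta<1-\frac1{2H}$. The counterexample also shows that the exponent $1-\frac\alpha2$ known for $\alpha$-stable L\'evy noise is optimal for time-dependent drifts.
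\end{abstract}

\noindent{\bf AMS 2020 Mathematics Subject Classification:} 60H50, 60G22, 60G52, 60H10

\noindent{\bf Keywords:} Fractional L\'evy process, linear fractional stable motion, path-by-path uniqueness, regularisation by noise

\section{Introduction}

We study the equation
\begin{equation}\label{sde}
X_t=x+\int_0^t b_r(X_r)\,\dd r+Z_t,\qquad t\in[0,1],
\end{equation}
in $\R^d$. The drift $b$ has spatial regularity $\beta<1$, possibly negative, and the noise has the form
\begin{equation}\label{noise}
Z_t=Y_t+\int_0^tK(t,s)\,L(\dd s),\qquad |K(t,s)|\asymp(t-s)^{H-1/\alpha}.
\end{equation}
Here $L$ is a L\'evy process whose small jumps scale with index $\alpha$, and $Y$ is any process independent of $L$. The main examples are linear fractional stable motion \cite{ST} and fractional L\'evy processes \cite{Ma}. The question is for which $\beta$ the noise restores uniqueness.

Much is known when the noise is Gaussian or Markovian. For Brownian motion and bounded drift, Davie \cite{Da} proved path-by-path uniqueness: for almost every noise path, \eqref{sde} has only one solution, adapted or not. For fractional Brownian motion, Catellier and Gubinelli \cite{CG} found the condition
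\begin{equation}\label{thr}
\beta>1-\frac1{2H},
\end{equation}
see also \cite{Le,Ge,GG}. For $\alpha$-stable L\'evy noise, where $H=1/\alpha$, strong well-posedness under \eqref{thr} is due to Priola \cite{P12} for $\alpha\ge1$ and to Chen, Zhang and Zhao \cite{CZZ} for all $\alpha$. Path-by-path uniqueness for L\'evy noise is treated in \cite{P18}. The classical counterexample of Tanaka, Tsuchiya and Watanabe \cite{TTW} only covers $\beta<1-\alpha$.

A fractional L\'evy process is in general neither Gaussian nor Markovian, so Girsanov's theorem and the Kolmogorov equation are both unavailable. The closest earlier result known to us is that of Harang and Ling \cite{HL}, who obtain well-posedness from the regularity of local times. That route costs about one derivative more than \eqref{thr}. Stochastic sewing has been adapted to L\'evy noise in \cite{BDG}, but the heavy tails impose an additional restriction there when $\alpha$ is small.

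We show that \eqref{thr} suffices for strong existence and path-by-path uniqueness (Theorem~\ref{main}), and that it is optimal for self-similar noises with stationary increments when $d\ge2$ (Theorem~\ref{sharp}). In particular:
\begin{itemize}
\item For linear fractional stable motion the threshold is $1-\frac1{2H}$, whatever the value of $\alpha$. This includes the range $H<1/\alpha$, $\alpha<2$, where the paths are unbounded on every interval. For $H<\frac12$ it allows distributional drifts.
\item For fractional L\'evy processes with kernel exponent $H-1/\alpha\ge0$, condition \eqref{thr} suffices for all $\alpha\in(0,2]$, including singular and asymmetric L\'evy measures.
\item For $K=1$ we recover the condition $\beta>1-\frac\alpha2$ without any PDE, and we show that uniqueness can fail throughout the gap $1-\alpha\le\beta<1-\frac\alpha2$.
\end{itemize}
We do not decide the endpoint $\beta=1-\frac1{2H}$. Our counterexample depends on time and needs $d\ge2$.

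The positive result rests on a bound for the conditional law of $X_t$ in Besov norms. Following Debussche and Fournier \cite{DF}, we approximate the solution over a short time window and use the characteristic function of the noise in that window. Two further steps remove all restrictions on $\alpha$. First, we condition on the jumps that are large relative to the window. Second, when the kernel is singular, even a small jump has a strong effect on the drift. We therefore split the window and treat these effects as conditionally independent summands instead of as errors. Path-by-path uniqueness then follows by the flow argument of Shaposhnikov \cite{Sh}. For the counterexample, the idea of a cascade of random shear flows tuned to central limit scaling is due to Hess-Childs and Rowan \cite{HR}, who use it for Gaussian noise. Our version needs only a bound on increments in probability. This matters because the path regularity of a jump-driven noise is far below $H$.

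Section~\ref{s2} introduces the noises and the notion of solution. Section~\ref{s3} contains the smoothing and stability estimates. The two theorems are proved in Sections~\ref{s4} and~\ref{s5}, and two standard lemmas in the appendix.

\section{Set-up}\label{s2}

Let $L$ be an $\R^d$-valued L\'evy process with Gaussian covariance $Q$ and L\'evy measure $\nu$. Let $Y$ be a jointly measurable process independent of $L$. We put $\F_t=\sigma(Y)\vee\sigma(L_s:s\le t)$ and $\E_t=\E[\,\cdot\,|\F_t]$. All $\sigma$-algebras are completed. The kernel $K$ is real and Borel. We assume that the integral in \eqref{noise} exists for every $t$ in the sense of \cite{RR}, and that $Z$ is a jointly measurable version.

\begin{definition}\label{class}
Let $\alpha\in(0,2]$ and $H>0$. We write $Z\in\mathcal V(\alpha,H)$ if, for some $c_0\ge1$,
\begin{enumerate}[(i)]
\item for all $r\in(0,1]$ and all unit vectors $e$,
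\[
c_0^{-1}r^{2-\alpha}\le\langle e,Qe\rangle+\int_{|z|\le r}\langle e,z\rangle^2\,\nu(\dd z)\le c_0r^{2-\alpha};
\]
\item $c_0^{-1}(t-s)^{H-1/\alpha}\le|K(t,s)|\le c_0(t-s)^{H-1/\alpha}$ for $0\le s<t\le1$;
\item $H<1$ or $H\ge1/\alpha$.
\end{enumerate}
\end{definition}

Condition (iii) is automatic if $\alpha\ge1$. Since $Y$ is arbitrary, it is enough that $L$ has an independent summand satisfying (i), provided both Volterra integrals exist.

\begin{example}\label{ex}
Let $L$ be a two-sided symmetric $\alpha$-stable process that is not supported on a proper subspace. For $H\in(0,1)$ with $H\neq1/\alpha$, linear fractional stable motion is
\[
Z_t=\int_{-\infty}^t\big((t-s)^{H-1/\alpha}-(-s)_+^{H-1/\alpha}\big)\,L(\dd s).
\]
It belongs to $\mathcal V(\alpha,H)$, with $Y_t$ the integral over $(-\infty,0]$. The same splitting applies to the fractional L\'evy processes of \cite{Ma} whose driver satisfies (i). Every non-degenerate $\alpha$-stable L\'evy process belongs to $\mathcal V(\alpha,1/\alpha)$.
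\end{example}

Let $(\Delta_j)_{j\ge-1}$ be the Littlewood--Paley blocks and put $\|g\|_\beta=\sup_j2^{j\beta}\|\Delta_jg\|_\infty$ for $\beta\in\R$. For $\beta\in(0,1)$ this is equivalent to the H\"older norm. By $\B^\beta$ we denote the measurable families $b=(b_t)_{t\in[0,1]}$ with $\|b\|_\beta:=\sup_t\|b_t\|_\beta<\infty$. We call $b$ \emph{smooth} if $b$ and each of its spatial derivatives are bounded. The drifts $b^k=\sum_{j\le k}\Delta_jb$ are smooth, and
\[
\|b^k\|_\beta\le C\|b\|_\beta,\qquad\|b-b^k\|_{\beta-1}\le C2^{-k}\|b\|_\beta,\qquad\|\nabla b\|_{\beta-1}\le C\|b\|_\beta .
\]
We also use Bernstein's inequalities. If $f$ is bounded and has its spectrum in the $j$-th dyadic annulus, $j\ge0$, then
\begin{equation}\label{bern}
\|\nabla f\|_\infty\le C2^j\|f\|_\infty,\qquad f=\operatorname{div}F\quad\text{with}\quad\|F\|_\infty\le C2^{-j}\|f\|_\infty .
\end{equation}
See \cite[Chapter 2]{BCD} for these facts. For a path $\varphi$, $[\varphi]_{\gamma;I}$ is the $\gamma$-H\"older seminorm on $I$, $[\varphi]_\gamma=[\varphi]_{\gamma;[0,1]}$, and $\|\varphi\|_{C^\gamma}=\|\varphi\|_\infty+[\varphi]_\gamma$.

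In terms of $\varphi=X-Z$, equation \eqref{sde} reads
\begin{equation}\label{ode}
\varphi_t=x+\int_0^tb_r(\varphi_r+Z_r)\,\dd r .
\end{equation}
For smooth $b$ it has a unique solution, which is adapted, and we define $T^b_{s,t}(y)=\int_s^tb_r(y+Z_r)\,\dd r$. For general $b$ we follow \cite{CG} and work with the limit of these fields.

\begin{definition}\label{sol}
Fix a realisation of $Z$ for which $T^{b^k}$ converges locally uniformly to a field $T$. A continuous path $\varphi$ with $\varphi_0=x$ is a \emph{solution} of \eqref{ode} if there are $C<\infty$ and $\varrho>1$ such that
\[
|\varphi_t-\varphi_s-T_{s,t}(\varphi_s)|\le C(t-s)^\varrho,\qquad0\le s\le t\le1 .
\]
\end{definition}

If $\beta\in(0,1)$, this is equivalent to \eqref{ode} with a Lebesgue integral. Indeed, \eqref{ode} gives the estimate with $\varrho=1+\beta$, and the converse follows by summing over partitions.

\section{Conditional smoothing and stability}\label{s3}

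In this section $Z\in\mathcal V(\alpha,H)$ and $\beta\in(1-\frac1{2H},1)\setminus\{0\}$. Thus
\[
\kappa:=(1-\beta)H\in(0,\tfrac12).
\]
Since $1-\beta=\kappa/H<(1-\kappa)/H$, we can fix $\eps\in(0,1)$ and an integer $n$ such that
\begin{equation}\label{par}
1-\beta+\eps<\frac{(1-\eps)(1-\kappa)}H,\qquad\eps n>1-\beta,\qquad2\eps\le\frac{(1-\eps)(1-H)}H\ \text{ if }H<1 .
\end{equation}
Constants may depend on $d,\alpha,H,c_0,\beta$ and on the parameters named in each statement. They never depend on $Y$ or on higher norms of a smooth drift.

\subsection{The noise in a short window}

Let $0\le u<t\le1$, $\delta=t-u$ and $\rho=\delta^{1/\alpha}$. Divide $(u,t]$ into consecutive intervals $J_1,\dots,J_n$ of equal length, and let $J_i'$ be the left half of $J_i$. Let $L^i$ consist of the Gaussian part of $L$ and its compensated jumps of size at most $\rho$, restricted to the times in $J_i'$. Put $L^0=L-\sum_{i=1}^nL^i$. By the L\'evy--It\=o decomposition, $Y,L^0,\dots,L^n$ are independent. We set
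\[
\G=\sigma(Y,L^0)\supset\F_u,\qquad\G_i=\G\vee\sigma(L^i),\qquad W^i_r=\int_0^rK(r,s)\,L^i(\dd s).
\]
We use $W^i_r$ only for $r\in[\sup J_i,t]$ or, if $H\ge1/\alpha$, for $r\in[u,t]$. In both cases $|K(r,s)|\le C\delta^H/\rho$ for the relevant $s$, and we take a version that is measurable in $r$. Note that $Z_t-\sum_iW^i_t$ is $\G$-measurable.

\begin{lemma}\label{window}
For these $r$ we have $\E|W^i_r|^2\le C\delta^{2H}$. Moreover, $W^i_t$ has a smooth density $p$ with $\|\nabla p\|_{L^1}\le C\delta^{-H}$.
\end{lemma}

\begin{proof}
The It\=o isometry and Definition~\ref{class}(i) give $\E|W^i_r|^2\le C\delta\cdot\delta^{2H}\rho^{-2}\cdot\rho^{2-\alpha}=C\delta^{2H}$.

Put $k(s)=\rho\,\delta^{-H}K(t,s)$. On $J_i'$ we have $C_1^{-1}\le|k|\le C_1$ for some $C_1\ge1$. The characteristic function of $\delta^{-H}W^i_t$ is $e^{-\psi}$, where
\[
\psi(\xi)=\int_{J_i'}\Big[\frac{k(s)^2}{2\rho^2}\langle\xi,Q\xi\rangle+\int_{|z|\le\rho}\Big(1-e^{\ii k(s)\langle\xi,z\rangle/\rho}+\frac{\ii k(s)\langle\xi,z\rangle}\rho\Big)\nu(\dd z)\Big]\dd s .
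\]
Since $|J_i'|=\rho^\alpha/(2n)$, the upper bound in (i) shows that each derivative of $\psi$ of order at least one is bounded by $C(1+|\xi|)$. For $|\xi|\ge1$, keep only the jumps with $|z|\le r_\xi:=\rho/(C_1|\xi|)$ and use $1-\cos y\ge y^2/3$ for $|y|\le1$. The lower bound in (i) yields
\[
\operatorname{Re}\psi(\xi)\ge c\rho^{\alpha-2}|\xi|^2r_\xi^{2-\alpha}=c'|\xi|^\alpha .
\]
Hence $e^{-\psi}$ stays in a bounded subset of the Schwartz space, uniformly in $u,t,i$. By Fourier inversion so does the density of $\delta^{-H}W^i_t$. Rescaling gives the claim.
\end{proof}

\subsection{Smoothing along regular paths}

The next definition describes how a path may depend on the randomness $L^1,\dots,L^n$.

\begin{definition}\label{reg}
Let $A,B\ge0$, with $B=0$ if $H\ge1$, and let $h\in(0,1]$. A continuous adapted process $\varphi$ is \emph{$(A,B)$-regular on scale $h$} if, whenever $0<\delta=t-u\le h$,
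\[
\varphi_t=\Theta+\sum_{i=1}^nV_i+\mathcal E,
\]
where $\Theta$ is $\G$-measurable, $V_i$ is $\G_i$-measurable with $|V_i|\le B\delta$, and $\E_u|\mathcal E|\le A\delta^{1+\beta H}$.
\end{definition}

Deterministic constants are $(0,0)$-regular, and convex combinations of $(A,B)$-regular processes are $(A,B)$-regular.

\begin{proposition}\label{smooth}
Let $\varphi$ be $(A,B)$-regular on scale $h$ and let $a\in(0,1-\beta]$. Then, for $g\in C_b^\infty(\R^d)$ and $0<t-s\le h$,
\[
|\E_sg(\varphi_t+Z_t)|\le C_{a,B}\,(1+Ah^{1-\kappa})\,(t-s)^{-aH}\,\|g\|_{-a}.
\]
\end{proposition}

\begin{proof}
The series $g=\sum_j\Delta_jg$ converges uniformly. For fixed $j$ write $f=\Delta_jg$, $N=2^j$ and $\Lambda=N(t-s)^H$, so that
\begin{equation}\label{block}
\|f\|_\infty\le\Lambda^a(t-s)^{-aH}\|g\|_{-a}.
\end{equation}
As $a>0$, the blocks with $\Lambda\le1$ contribute at most $C(t-s)^{-aH}\|g\|_{-a}$.

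Let $\Lambda>1$. We choose the window $\delta=(t-s)\Lambda^{-(1-\eps)/H}$, so that $u=t-\delta>s$ and $N\delta^H=\Lambda^\eps$. By Definition~\ref{reg},
\[
\varphi_t+Z_t=U+\sum_{i=1}^nS_i+\mathcal E,\qquad S_i=W^i_t+V_i,
\]
with a $\G$-measurable $U$. By \eqref{bern}, dropping $\mathcal E$ changes $\E_sf(\varphi_t+Z_t)$ by at most
\begin{equation}\label{err}
CAN\delta^{1+\beta H}\|f\|_\infty=CA\Lambda^\eps\delta^{1-\kappa}\|f\|_\infty\le CAh^{1-\kappa}\Lambda^{\eps-(1-\eps)(1-\kappa)/H}\|f\|_\infty .
\end{equation}

Given $\G$, the variables $S_1,\dots,S_n$ are independent. Let $P_if(y)=\E[f(y+S_i)|\G]$, defined through a regular conditional law. This is a convolution operator, so it does not enlarge the spectrum. The variable $W^i_t$ is independent of $\G$. For any bounded $\tilde f$ with spectrum in the $j$-th annulus, \eqref{bern}, an integration by parts and Lemma~\ref{window} therefore give
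\[
\|P_i\tilde f\|_\infty\le\sup_y|\E\tilde f(y+W^i_t)|+B\delta\|\nabla\tilde f\|_\infty\le C\Big(\frac1{N\delta^H}+BN\delta\Big)\|\tilde f\|_\infty .
\]
If $B\ne0$, then $H<1$ and $N\delta=\Lambda^\eps\delta^{1-H}\le\Lambda^{-\eps}$ by \eqref{par}. Thus the bracket is at most $(1+B)\Lambda^{-\eps}$. Applying the bound $n$ times, we get
\begin{equation}\label{mainterm}
\Big|\E\Big[f\Big(U+\sum_iS_i\Big)\Big|\G\Big]\Big|=|(P_1\cdots P_nf)(U)|\le C_B\Lambda^{-\eps n}\|f\|_\infty .
\end{equation}
Since $\F_s\subset\G$, the same bound holds for $\E_s$. Insert \eqref{block} into \eqref{err} and \eqref{mainterm}. By \eqref{par} both resulting powers of $\Lambda$ are negative, so they can be summed over the blocks with $\Lambda>1$.
\end{proof}

To pass from conditional expectations to moments we use the following form of the stochastic sewing argument \cite{Le}. Its proof is in the appendix.

\begin{lemma}\label{mom}
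Let $w$ be bounded, jointly measurable and adapted, and put $I_t=\int_0^tw_r\,\dd r$. Suppose that $|\E_sw_t|\le M(t-s)^{-\theta}$ for $0<t-s\le h$, where $\theta\in(0,\frac12)$. Then, for such $s,t$ and all $m\ge1$,
\[
(\E_s|I_t-I_s|^m)^{1/m}\le C_\theta\sqrt m\,M(t-s)^{1-\theta}.
\]
If $h=1$ and $0<\gamma<1-\theta$, then also $\|[I]_\gamma\|_{L^m}\le C_{\theta,\gamma}\sqrt m\,M$.
\end{lemma}

\begin{lemma}\label{solreg}
Let $b$ be smooth with $\|b\|_\beta\le R$. Then the solution $\varphi$ of \eqref{ode} is $(A,B)$-regular on scale $1$, with $A$ and $B$ depending on $b$ only through $R$.
\end{lemma}

\begin{proof}
By Definition~\ref{class}(iii), one of the following cases applies.

\underline{Case 1: $\beta>0$ and $H<1$.} Take $\Theta=\varphi_u$ and
\[
V_i=\int_{J_i}b_r\Big(\varphi_u+Z_r-\sum_{k<i}W^k_r\Big)\dd r .
\]
For $r\in J_i$, the variable $Z_r-\sum_{k<i}W^k_r$ depends only on $Y$, $L^0$ and $L^i$. Hence $V_i$ is $\G_i$-measurable, and clearly $|V_i|\le CR\delta$. As $|\varphi_r-\varphi_u|\le CR\delta\le CR\delta^H$, the H\"older continuity of $b$ gives
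\[
|\mathcal E|\le CR\sum_{i=1}^n\int_{J_i}\Big(CR\delta^H+\sum_{k<i}|W^k_r|\Big)^\beta\dd r .
\]
The $W^k$ are independent of $\F_u$, so Lemma~\ref{window} yields $\E_u|\mathcal E|\le C_R\delta^{1+\beta H}$.

\underline{Case 2: $\beta>0$ and $H\ge1/\alpha$.} Put $W=\sum_iW^i$. Let $\varphi^0$ be the solution on $[u,t]$ that starts from $\varphi_u$ and is driven by $Z-W$. It is $\G$-measurable, by Picard iteration. Take $\Theta=\varphi^0_t$ and $V_i=0$. The quantity $D=\sup_{[u,t]}|\varphi-\varphi^0|$ satisfies
\[
D\le CR\,\delta D^\beta+CR\int_u^t|W_r|^\beta\dd r\le\frac D2+C_R\delta^{1/(1-\beta)}+CR\int_u^t|W_r|^\beta\dd r .
\]
Since $\kappa<1$, we have $1/(1-\beta)\ge1+\beta H$. Lemma~\ref{window} now gives $\E_uD\le C_R\delta^{1+\beta H}$.

\underline{Case 3: $\beta<0$.} Let $A(h)$ be the least constant such that
\[
\E_u|\varphi_t-\varphi_u|\le A(h)(t-u)^{1+\beta H}\qquad\text{for }0<t-u\le h .
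\]
It is finite because $b$ is bounded. With $\Theta=\varphi_u$ and $V_i=0$, the process $\varphi$ is $(A(h),0)$-regular on scale $h$. Apply Proposition~\ref{smooth} with $a=-\beta$, and then Lemma~\ref{mom} with $\theta=-\beta H<\kappa$. This gives
\[
A(h)\le CR\,\big(1+A(h)h^{1-\kappa}\big).
\]
Hence $A(h)\le2CR$ for some $h$ that depends only on $R$. Splitting a longer interval into at most $1+1/h$ pieces bounds $A(1)$.
\end{proof}

\subsection{Stability}

From now on we fix $\gamma\in(\frac12,1-\kappa)$. The next lemma is the usual bound for linear Young equations, and is also proved in the appendix.

\begin{lemma}\label{young}
Let $\Gamma$ and $\Xi$ be Lipschitz paths of matrices and vectors, with $\Xi_0=0$. If $D_t=D_0+\int_0^t\dot\Gamma_rD_r\,\dd r+\Xi_t$, then
\[
\|D\|_{C^\gamma}\le C\exp\big(C[\Gamma]_\gamma^{1/\gamma}\big)\big(|D_0|+[\Xi]_\gamma\big).
\]
\end{lemma}

\begin{proposition}\label{stab}
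Let $b,\bar b$ be smooth with $\|b\|_\beta,\|\bar b\|_\beta\le R$, and let $\varphi,\bar\varphi$ be the corresponding solutions started from $x,\bar x$. For every $m\ge1$,
\[
\big\|\,\|\varphi-\bar\varphi\|_{C^\gamma}\big\|_{L^m}+\big\|\,\|T^b_{0,\cdot}(x)-T^{\bar b}_{0,\cdot}(\bar x)\|_{C^\gamma}\big\|_{L^m}\le C_{R,m,\gamma}\big(|x-\bar x|+\|b-\bar b\|_{\beta-1}\big).
\]
\end{proposition}

\begin{proof}
The difference $D=\varphi-\bar\varphi$ solves the equation of Lemma~\ref{young} with
\[
\dot\Gamma_r=\int_0^1\nabla b_r\big(v\varphi_r+(1-v)\bar\varphi_r+Z_r\big)\,\dd v,\qquad\dot\Xi_r=(b_r-\bar b_r)(\bar\varphi_r+Z_r).
\]
By Lemma~\ref{solreg}, all the processes $v\varphi+(1-v)\bar\varphi$ are regular with the same constants. Proposition~\ref{smooth} with $a=1-\beta$ and Lemma~\ref{mom} with $\theta=\kappa$ give, for all $m\ge1$,
\[
\|[\Gamma]_\gamma\|_{L^m}\le C_{R,\gamma}\sqrt m,\qquad\|[\Xi]_\gamma\|_{L^m}\le C_{R,\gamma}\sqrt m\,\|b-\bar b\|_{\beta-1}.
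\]
Thus $[\Gamma]_\gamma$ has a Gaussian tail. As $1/\gamma<2$, the exponential factor in Lemma~\ref{young} has moments of all orders, and H\"older's inequality bounds the first term.

For the second term, apply the same two results to the zero process and to $g_r=b_r(x+\cdot)-\bar b_r(\bar x+\cdot)$. Here $\|g_r\|_{\beta-1}\le CR|x-\bar x|+\|b-\bar b\|_{\beta-1}$.
\end{proof}

\section{Well-posedness above the threshold}\label{s4}

The spaces $\B^\beta$ decrease in $\beta$. Existence and uniqueness in the following theorem therefore hold for every $\beta$ that satisfies \eqref{thr}.

\begin{theorem}\label{main}
Let $Z\in\mathcal V(\alpha,H)$, $\beta\in(1-\frac1{2H},1)\setminus\{0\}$ and $b\in\B^\beta$. Almost surely, the fields $T^{b^k}$ converge locally uniformly, and for every $x\in\R^d$ equation \eqref{ode} has exactly one solution. It is the limit of the solutions with drifts $b^k$, and is therefore adapted to the completed filtration of $Z$. The estimate of Proposition~\ref{stab} holds for all $b,\bar b\in\B^\beta$ of norm at most $R$.
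\end{theorem}

The idea is to construct a flow $\Phi$ that is almost Lipschitz in space. If $\varphi$ is any solution, the increments of $s\mapsto\Phi_{s,t}(\varphi_s)$ are then of order higher than one, so this map is constant.

\begin{proof}
For a map $F:\R^d\to C^\gamma$, $\eta\in(0,1)$ and $M\ge1$, let $\|F\|_{\eta,M}$ denote its $\eta$-H\"older norm on the ball of radius $M$.

\underline{Part I: existence.} For dyadic $s\in[0,1]$ let $t\mapsto\Phi^k_{s,t}(x)$ be the solution with drift $b^k\mathbf 1_{[s,1]}$ started from $x$. Put $F_k=\Phi^{k+1}_{s,\cdot}-\Phi^k_{s,\cdot}$. For $\eta<\eta'<1$, Proposition~\ref{stab} gives
\[
\big\|\,\|F_k(x)\|_{C^\gamma}\big\|_{L^m}\le C2^{-k},\qquad\big\|\,\|F_k(x)-F_k(y)\|_{C^\gamma}\big\|_{L^m}\le C2^{-k(1-\eta')}|x-y|^{\eta'},
\]
where the second bound interpolates between $C2^{-k}$ and $C|x-y|$. By Kolmogorov's criterion, $\|\,\|F_k\|_{\eta,M}\|_{L^m}\le C2^{-k(1-\eta')}$ for large $m$, uniformly in $s$.

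We may start from $b^{-2}=0$. Summing over $k$ shows that $\Phi^k_{s,\cdot}$ converges almost surely, in every norm $\|\cdot\|_{\eta,M}$, to a limit $\Phi_{s,\cdot}$. Each moment of $\|\Phi_{s,\cdot}\|_{\eta,M}$ is bounded uniformly in $s$. In the same way, $T^{b^k}_{0,\cdot}$ converges to a limit $T_{0,\cdot}$ in these norms. By the Borel--Cantelli lemma, almost surely and for all $\eta<1$, $M\ge1$ and $\vartheta>0$,
\begin{equation}\label{BC}
\sup_{l\ge0}\ 2^{-\vartheta l}\max_{s\in2^{-l}\mathbb Z\cap[0,1]}\|\Phi_{s,\cdot}\|_{\eta,M}<\infty .
\end{equation}
We fix a realisation with all these properties. The identity $\Phi_{s,t}=\Phi_{u,t}\circ\Phi_{s,u}$ for dyadic $s\le u\le t$ passes to the limit.

Let $\gamma(1+\eta)>1$. Suppose that $\varphi$ solves the equation on $[u,v]$ with a smooth drift whose field is $T$, and that $|\varphi|\le M$ there. Then
\begin{equation}\label{sew}
|\varphi_v-\varphi_u-T_{u,v}(\varphi_u)|\le C\|T_{0,\cdot}\|_{\eta,M}\,[\varphi]_{\gamma;[u,v]}^\eta\,(v-u)^{\gamma(1+\eta)} .
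\end{equation}
Indeed, the sums $\sum_iT_{t_i,t_{i+1}}(\varphi_{t_i})$ along the dyadic partitions of $[u,v]$ converge to $\varphi_v-\varphi_u$. The $l$-th refinement adds at most $2^l$ terms, each bounded by $\|T_{0,\cdot}\|_{\eta,M}[\varphi]^\eta_{\gamma;[u,v]}(2^{-l}(v-u))^{\gamma(1+\eta)}$.

Letting $k\to\infty$, we obtain \eqref{sew} for the limiting field $T$ and $\varphi=\Phi_{s,\cdot}(x)$, on every $[u,v]\subset[s,1]$ where $|\varphi|<M$. In particular, $\Phi_{0,\cdot}(x)$ is a solution. The stability estimate follows from Fatou's lemma.

\underline{Part II: uniqueness.} Let $\varphi$ be any solution, with exponent $\varrho>1$, and put $M=\|\varphi\|_\infty+2$. Since $\gamma>\frac12$, we can choose $\eta<1$ and $\vartheta\in(0,\gamma)$ such that
\[
\lambda:=\min\{\varrho,\gamma(1+\eta)\}\qquad\text{satisfies}\qquad\lambda\eta-2\vartheta>1 .
\]
Let $t$ be dyadic and $t_i=i2^{-l}$. For large $l$, \eqref{BC} shows that $\Phi_{t_i,\cdot}(\varphi_{t_i})$ stays in the ball of radius $M-1$ during $[t_i,t_{i+1}]$. Comparing Definition~\ref{sol} with \eqref{sew} gives
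\[
|\varphi_{t_{i+1}}-\Phi_{t_i,t_{i+1}}(\varphi_{t_i})|\le C2^{(\vartheta-\lambda)l}.
\]
By the flow property and \eqref{BC},
\begin{align*}
|\varphi_t-\Phi_{0,t}(x)|&\le\sum_{t_i<t}\big|\Phi_{t_{i+1},t}(\varphi_{t_{i+1}})-\Phi_{t_{i+1},t}\big(\Phi_{t_i,t_{i+1}}(\varphi_{t_i})\big)\big|\\
&\le C2^l\,2^{\vartheta l}\,2^{(\vartheta-\lambda)\eta l}\longrightarrow0\qquad(l\to\infty).
\end{align*}
By continuity, $\varphi=\Phi_{0,\cdot}(x)$.
\end{proof}

\begin{remark}\label{improper}
Suppose in addition that $b$ is smooth on $[t_0,1]$ for every $t_0>0$. Call a path \emph{classical} if it is continuous on $[0,1]$, starts from $x$ and solves the differential equation on $(0,1]$. For such a path and a compact interval $I\subset(0,1]$, \eqref{sew} gives $[\varphi]_{\gamma;I}\le C(1+[\varphi]_{\gamma;I}^\eta)$ with $C$ independent of $I$. Hence $[\varphi]_\gamma<\infty$, and by \eqref{sew} the path is a solution in the sense of Definition~\ref{sol}. So above the threshold there is at most one classical path, also when $\beta<0$.
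\end{remark}

\section{Non-uniqueness below the threshold}\label{s5}

In this section Definition~\ref{class} is not needed, and the parameters fixed in Section~\ref{s3} are released.

\begin{theorem}\label{sharp}
Let $d\ge2$ and $H>0$. Let $Z$ be a process of the form \eqref{noise}, with an arbitrary kernel, such that for some $p\in(0,2]$
\begin{equation}\label{inc}
\E\min\{|Z_t-Z_s|^p,1\}\le C|t-s|^{pH},\qquad s,t\in[0,1].
\end{equation}
For every $\beta<1-\frac1{2H}$ there is a deterministic, divergence-free $b\in\B^\beta$, smooth on $[t_0,1]$ for every $t_0>0$, with the following properties for $x=0$.
\begin{enumerate}[(i)]
\item Almost surely there are at least two classical paths.
\item Pathwise uniqueness fails. That is, on a filtered extension of the probability space on which $L$ remains a L\'evy process, there are two adapted classical paths that differ with positive probability.
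\end{enumerate}
\end{theorem}

If $\beta>0$, the drift is bounded, and classical paths are just the solutions of \eqref{ode}. The construction is a cascade of shears. A shear of frequency $N$ turns a separation of order $1/N$ in one coordinate into a separation of order roughly $N^{-\beta-1/(2H)}$ in the other. Below the threshold this is much larger than $1/N$.

\begin{proof}
Increasing $\beta$, we may assume that $\beta>-\frac1{2H}$. Choose $\eps>0$ and $\lambda$ such that
\[
\zeta:=\beta+\frac{1+\eps}{2H}\in(0,1),\qquad1<\lambda<\frac1\zeta .
\]

\underline{Part I: a random drift.} Let $j_0$ be large. For $j\ge j_0$ put $N_j=\exp(\lambda^j)$ and $I_j=(2^{-j-1},2^{-j}]$. Divide $I_j$ into blocks $J$ of a common length $\tau_j$ with
\[
\tfrac12N_j^{-(1+\eps)/H}\le\tau_j\le N_j^{-(1+\eps)/H}.
\]
Let $e_j$ be the first coordinate vector for odd $j$ and the second for even $j$. Let $a=(a_J)$ be independent complex random variables, independent of the noise, whose real and imaginary parts are independent and uniform on $[-1,1]$. Define
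\[
b_t(y)=N_j^{-\beta}\operatorname{Re}\big(a_Je^{\ii N_j\langle y,e_j\rangle}\big)\,e_{j-1},\qquad t\in J\subset I_j,
\]
and $b_t=0$ at all other times. For every value of $a$, this drift is divergence-free, belongs to $\B^\beta$, and is smooth away from $t=0$. Until we fix $a$, probabilities refer to both $a$ and the noise.

During $I_j$, the coordinate $y=\langle\varphi,e_j\rangle$ of a solution is constant. By time $t\in I_j$ the solution has moved in the direction $e_{j-1}$ by
\begin{equation}\label{move}
N_j^{-\beta}\operatorname{Re}\big(e^{\ii N_jy}G_j(t)\big),\qquad G_j(t)=\sum_{J\subset I_j}a_J\int_{J\cap[0,t]}e^{\ii N_j\langle Z_r,e_j\rangle}\dd r .
\end{equation}
Put $M_j=N_j^{-\beta}\sup_t|G_j(t)|$. Doob's inequality, applied conditionally on the noise, gives $\E M_j\le CN_j^{-\beta}\sqrt{\tau_j}\le CN_j^{-\zeta}$. Hence $\sum_jM_j<\infty$ almost surely.

For $k\ge j_0$, let $\varphi^k$ and $\bar\varphi^k$ be equal to $0$ and $(\pi/N_k)e_k$ on $[0,2^{-k-1}]$, and let them solve the equation afterwards. Their oscillation on $[0,2^{-j}]$ is at most $\sum_{i\ge j}M_i$, and they are uniformly Lipschitz on $[2^{-j},1]$. Almost surely, the sequence of pairs is therefore relatively compact in $C([0,1];\R^{2d})$, and each limit point is a pair of classical paths started from $0$.

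\underline{Part II: the separation survives.} For $j_0\le j\le k$ let $D_j$ be the value of $\langle\varphi^k-\bar\varphi^k,e_j\rangle$ at time $2^{-j-1}$, and put
\[
S_j^k=\big\{|e^{\ii N_jD_j}-1|\ge2^{-j}\big\}.
\]
The event $S_k^k$ is certain. We claim that
\begin{equation}\label{step}
\P(S_j^k\setminus S_{j-1}^k)\le q_j:=C\big(2^{-j}+N_j^{-\eps p}\big),\qquad j_0<j\le k .
\end{equation}
Condition on the noise and on the coefficients of all blocks before $I_j$. By \eqref{move}, $D_{j-1}$ is then a constant plus a linear combination of independent uniform variables. Its conditional variance is
\[
\sigma^2=\tfrac13N_j^{-2\beta}\,|e^{\ii N_jD_j}-1|^2\sum_{J\subset I_j}|w_J|^2,\qquad w_J=\int_Je^{\ii N_j\langle Z_r,e_j\rangle}\dd r .
\]
By \eqref{inc}, the non-negative variable
\[
\tau_j^2-|w_J|^2=\int_J\int_J\big(1-\cos(N_j\langle Z_r-Z_s,e_j\rangle)\big)\,\dd r\,\dd s
\]
has mean at most $C\tau_j^2(N_j\tau_j^H)^p\le C\tau_j^2N_j^{-\eps p}$. There are $|I_j|/\tau_j$ blocks. By Markov's inequality, $\sum_J|w_J|^2\ge\frac12|I_j|\tau_j$ outside an event of probability at most $CN_j^{-\eps p}$. On $S_j^k$ and outside that event,
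\[
\sigma\ge c\,2^{-3j/2}N_j^{-\zeta}\ge N_j^{-1/\lambda}=N_{j-1}^{-1},
\]
provided $j_0$ is large enough.

The conditional density $f$ of $D_{j-1}$ is log-concave, so it is unimodal and bounded by $C/\sigma$. With the period $\ell=2\pi/N_{j-1}$, unimodality gives
\[
\sum_{l\in\mathbb Z}f(y+l\ell)\le\frac1\ell+\sup f\le CN_{j-1}.
\]
The event $S_{j-1}^k$ fails exactly when $D_{j-1}$ lies in an $\ell$-periodic set of measure at most $C2^{-j}/N_{j-1}$ per period. This has conditional probability at most $C2^{-j}$, which proves \eqref{step}. Consequently,
\begin{equation}\label{surv}
\P(S_j^k)\ge1-\sum_{i>j}q_i\quad(k\ge j),\qquad|\varphi^k-\bar\varphi^k|(2^{-j-1})\ge\frac{2^{-j}}{N_j}\quad\text{on }S_j^k .
\end{equation}

\underline{Part III: passage to the limit.} The series $\sum_iq_i$ converges. By \eqref{surv} and Fatou's lemma, almost surely there is a $j$ such that $S_j^k$ occurs for infinitely many $k$. A limit point along these $k$ is a pair of distinct classical paths. By Fubini's theorem, (i) and the compactness statement of Part I hold for almost every $a$.

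Fix $j$ with $\sum_{i>j}q_i<1$. Fatou's lemma also gives $\limsup_k\P(S_j^k\,|\,a)>0$ on a set of $a$ of positive measure. Fix a value of $a$ with all these properties, and a subsequence along which $\P(S_j^k\,|\,a)\ge c>0$.

The pairs $(\varphi^k,\bar\varphi^k)$ are tight, so a further subsequence converges stably, see \cite[Chapter 3]{HLu}. This means that there is a probability $\bar\P$ on $\Omega\times C([0,1];\R^{2d})$, with first marginal $\P$, such that
\[
\E F(\omega,\varphi^k,\bar\varphi^k)\longrightarrow\bar\E F(\omega,\varphi,\bar\varphi)
\]
for every bounded measurable $F$ that is continuous in the two paths. Taking for $F$ the truncated defect in the equation on $[t_0,1]$, and then the truncated initial values, shows that $\varphi$ and $\bar\varphi$ are classical paths started from $0$. By \eqref{surv} and the portmanteau theorem, they differ with probability at least $c$.

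Finally, $\varphi^k$ and $\bar\varphi^k$ are adapted. Let $\xi$ be bounded and $\F_t$-measurable, let $f$ be a bounded continuous function of the two paths up to time $t$, and let $g$ be a bounded function of the increments of $L$ after $t$. The identity $\E[\xi fg]=\E[\xi f]\,\E[g]$ holds for each $k$ and passes to the limit. Hence $L$ is a L\'evy process in the filtration generated by $(\F_t)$, $\varphi$ and $\bar\varphi$. This proves (ii).
\end{proof}

\begin{corollary}
Let $d\ge2$. Let $Z$ be either the linear fractional stable motion of Example~\ref{ex}, or a non-degenerate strictly $\alpha$-stable L\'evy process with $H=1/\alpha$. If $\beta>1-\frac1{2H}$, then \eqref{sde} has a strong, path-by-path unique solution for every $b\in\B^\beta$. If $\beta<1-\frac1{2H}$, then path-by-path uniqueness and pathwise uniqueness both fail for some $b\in\B^\beta$.
\end{corollary}

\begin{proof}
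The first assertion is Theorem~\ref{main}. In both cases $Z_t-Z_s$ has the law of $(t-s)^HZ_1$, and $\E|Z_1|^p<\infty$ for $p<\alpha$. Thus \eqref{inc} holds and Theorem~\ref{sharp} applies.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{mom}]
We argue coordinatewise. Write $I_{u,v}=I_v-I_u$, so that $|\E_uI_{u,v}|\le2M(v-u)^{1-\theta}$. Divide $[s,t]$ into $2^l$ equal intervals $[t_i,t_{i+1}]$ with midpoints $u_i$, and put $S_l=\sum_i\E_{t_i}I_{t_i,t_{i+1}}$. Then
\[
S_{l+1}-S_l=\sum_i(\E_{u_i}-\E_{t_i})I_{u_i,t_{i+1}}
\]
is a sum of $2^l$ martingale differences, each bounded by $4M(2^{-l}(t-s))^{1-\theta}$. By the Azuma--Hoeffding inequality, its conditional $L^m$ norm is at most $C\sqrt m\,M(t-s)^{1-\theta}2^{-l(1/2-\theta)}$. This is summable in $l$. Moreover, $I_{s,t}-S_l$ is a sum of $2^l$ martingale differences bounded by $2^{1-l}\|w\|_\infty$, so it tends to zero. The first claim follows.

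For the second claim, dyadic chaining gives $[I]_\gamma\le C\sum_l2^{\gamma l}\max_i|I_{i2^{-l},(i+1)2^{-l}}|$. Estimating the $l$-th maximum in $L^{m+l}$ bounds its $L^m$ norm by $C\sqrt{m+l}\,M2^{-l(1-\theta)}$. It remains to sum over $l$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{young}]
Let $I$ be an interval with left endpoint $s$ and length at most $h$. As $\gamma>\frac12$, Young's estimate
\[
\Big|\int_u^v\dot\Gamma_r(D_r-D_u)\,\dd r\Big|\le C[\Gamma]_\gamma[D]_{\gamma;I}(v-u)^{2\gamma},\qquad[u,v]\subset I,
\]
gives, for some $C_1\ge1$,
\[
[D]_{\gamma;I}\le[\Gamma]_\gamma\big(|D_s|+C_1h^\gamma[D]_{\gamma;I}\big)+[\Xi]_\gamma .
\]
Choose $h=\min\{1,(2C_1[\Gamma]_\gamma)^{-1/\gamma}\}$. Then
\[
[D]_{\gamma;I}\le2[\Gamma]_\gamma|D_s|+2[\Xi]_\gamma,\qquad\sup_I|D|\le2|D_s|+2[\Xi]_\gamma .
\]
Iterating over at most $2+C[\Gamma]_\gamma^{1/\gamma}$ such intervals proves the claim.
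\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{BDG} O. Butkovsky, K. Dareiotis, M. Gerencs\'er, Strong rate of convergence of the Euler scheme for SDEs with irregular drift driven by L\'evy noise, arXiv preprint, 2022.
\bibitem{CG} R. Catellier, M. Gubinelli, Averaging along irregular curves and regularisation of ODEs, \emph{Stochastic Process. Appl.} 126 (2016).
\bibitem{CZZ} Z.-Q. Chen, X. Zhang, G. Zhao, Supercritical SDEs driven by multiplicative stable-like L\'evy processes, \emph{Trans. Amer. Math. Soc.} 374 (2021).
\bibitem{Da} A. M. Davie, Uniqueness of solutions of stochastic differential equations, \emph{Int. Math. Res. Not.} (2007).
\bibitem{DF} A. Debussche, N. Fournier, Existence of densities for stable-like driven SDE's with H\"older continuous coefficients, \emph{J. Funct. Anal.} 264 (2013).
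\bibitem{GG} L. Galeati, M. Gerencs\'er, Solution theory of fractional SDEs in complete subcritical regimes, \emph{Forum Math. Sigma} 13 (2025).
\bibitem{Ge} M. Gerencs\'er, Regularisation by regular noise, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 11 (2023).
\bibitem{HL} F. A. Harang, C. Ling, Regularity of local times associated with Volterra--L\'evy processes and path-wise regularization of stochastic differential equations, \emph{J. Theoret. Probab.} 35 (2022).
\bibitem{HLu} E. H\"ausler, H. Luschgy, \emph{Stable Convergence and Stable Limit Theorems}, Springer, 2015.
\bibitem{HR} E. Hess-Childs, K. Rowan, Sharp pathwise nonuniqueness for additive SDEs, preprint (cited from memory).
\bibitem{Le} K. L\^e, A stochastic sewing lemma and applications, \emph{Electron. J. Probab.} 25 (2020).
\bibitem{Ma} T. Marquardt, Fractional L\'evy processes with an application to long memory moving average processes, \emph{Bernoulli} 12 (2006).
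\bibitem{P12} E. Priola, Pathwise uniqueness for singular SDEs driven by stable processes, \emph{Osaka J. Math.} 49 (2012).
\bibitem{P18} E. Priola, Davie's type uniqueness for a class of SDEs with jumps, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018).
\bibitem{RR} B. S. Rajput, J. Rosi\'nski, Spectral representations of infinitely divisible processes, \emph{Probab. Theory Related Fields} 82 (1989).
\bibitem{ST} G. Samorodnitsky, M. S. Taqqu, \emph{Stable Non-Gaussian Random Processes}, Chapman \& Hall, 1994.
\bibitem{Sh} A. V. Shaposhnikov, Some remarks on Davie's uniqueness theorem, \emph{Proc. Edinb. Math. Soc.} 59 (2016).
\bibitem{TTW} H. Tanaka, M. Tsuchiya, S. Watanabe, Perturbation of drift-type for L\'evy processes, \emph{J. Math. Kyoto Univ.} 14 (1974).
\end{thebibliography}

\end{document}
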